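# Tight locality bounds for packing and covering, and faster massively parallel b-matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that α-approximating a packing or covering linear program takes Ω(log n / log α) rounds in the LOCAL model. In terms of the maximum degree Δ, it takes Ω((log Δ / log α)²) rounds for α ≥ log Δ. Both bounds match the 2006 algorithms of Kuhn, Moscibroda and Wattenhofer, and both also hold for minimum dominating set. The previous lower bounds were roughly the square roots of these.

We also give a sublinear-memory MPC algorithm for O(1)-approximate b-matching that takes O(√(log λ / log log λ)) rounds on graphs of arboricity λ. This answers a question of Łącki, Mitrović, Ramachandran and Sheu. It gives o(√log n) rounds on all graphs, which is new even for ordinary matching.

## 1. Introduction

Łącki, Mitrović, Ramachandran and Sheu [LMRS] study allocation, where each request is assigned to one capacitated resource. They approximate it in O(log λ) LOCAL rounds and compress this to O(√(log λ) · log log λ) rounds of sublinear-memory MPC.

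How far do such bounds extend? They ask explicitly about b-matching. The general problem, in which a request may need a bundle of resources, is a packing LP. The locality of packing LPs and their covering duals has been studied since Papadimitriou and Yannakakis [PY]. We treat both b-matching and the general problem.

A set system (U, 𝒮) defines two programs over y ≥ 0:

- **Covering:** minimize ∑_S y_S subject to ∑_{S∋u} y_S ≥ 1 for every u ∈ U.
- **Packing:** maximize ∑_u y_u subject to ∑_{u∈S} y_u ≤ 1 for every S ∈ 𝒮.

The communication network joins each variable to its constraints. It has n nodes and maximum degree Δ. **Dominating set** is covering by closed neighborhoods in a graph, with that graph as the network.

### Previous results

Kuhn, Moscibroda and Wattenhofer [KMW06, KMW16], extending [KW], gave LP algorithms with the following guarantees:

- ratio O(n^{1/k}) in O(k) rounds;
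- ratio 1+ε in O(log n / ε) rounds;
- ratio Δ^{O(1/k)} in O(k²) rounds.

Randomized rounding gives integral covers at an extra factor O(log Δ). For constant or polylogarithmic ratios, their lower bounds are Ω(√(log n / log log n)) and Ω(log Δ / log log Δ). To my knowledge these have remained the best bounds for the LPs.

Stronger bounds in n are known for *integral* problems at small ratios. Chang and Li [CL] prove Ω(log n / ε) for ratio 1+ε. Fleming, Hopkins and Yoshida [FHY] derive locality bounds from sensitivity bounds, which they prove for set cover and dominating set at ratios up to log^β n, for an absolute constant β > 0. Theorem 1 overlaps with these results in that range. Khoury and Schild [KS] recently proved Ω(log n / log log n) for maximal independent set.

In sublinear-memory MPC, the best previous bound for approximate matching on general graphs is O(√(log n) · log log n), due to Ghaffari and Uitto [GU]. For O(1)-approximate b-matching, [LMRS] ask whether o(log n) or o(log λ) rounds are possible.

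### New results

The lower bounds allow randomization, unbounded messages and unbounded local computation. They hold even if the algorithm outputs a *fractional* solution and is compared with the *integral* optimum.

**Theorem 1.** For every α ≥ 2 and k ≥ 1, each of covering, packing and dominating set has an instance with α^{O(k)} nodes on which no k-round LOCAL algorithm has ratio α.

**Theorem 2.** For every α ≥ 2 and k ≥ 1, each of these problems has an instance of maximum degree (αk)^{O(√k)} on which no k-round LOCAL algorithm has ratio α.

Together with the algorithms above, these theorems determine the round complexity of α-approximating the LPs. For an absolute constant c > 0, it is

$$\Theta\!\left(\frac{\log n}{\log\alpha}\right)\quad(2\le\alpha\le n^c)$$

as a function of n, and

$$\Theta\!\left(\frac{\log^2\Delta}{\log^2\alpha}\right)\quad(\log\Delta\le\alpha\le\Delta^c)$$

as a function of Δ. The same bounds are tight for integral set cover and dominating set once α ≥ log² n, respectively α ≥ log² Δ.

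| Packing and covering LPs | Previous lower bound | New, tight bound |
|---|---|---|
| Rounds for constant ratio | √(log n / log log n) | log n |
| Ratio after k ≤ c log n rounds | n^{Ω(1/k²)}/k | n^{Θ(1/k)} |
| Rounds for ratio polylog Δ | log Δ / log log Δ | (log Δ / log log Δ)² |

Since λ ≤ Δ, the O(log λ) locality of allocation does not extend to general packing. Theorem 1 also separates general packing from matching, which has a constant-factor approximation in O(log n / (log log n)²) rounds [DP].

For b-matching, the MPC bound of [LMRS] does extend, and it can be improved.

**Theorem 3.** Fix γ ∈ (0,1). Suppose we are given a graph with n vertices and m edges, positive integer capacities b_v, and an upper bound λ ∈ [16,n] on its arboricity. With high probability, an O(1)-approximate maximum b-matching can be computed in

$$O\big(\sqrt{\log\lambda/\log\log\lambda}\big)$$

MPC rounds, with O(n^γ) words per machine and Õ(m + n^{1+γ}) words in total.

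Taking λ = n covers all graphs. For ordinary matching, the standard boosting reduction [McG] then gives ratio 1+ε in O_ε(√(log n / log log n)) rounds.

## 2. Preliminaries for the lower bounds

Nodes have distinct identifiers from a polynomial range, port numbers and private randomness. They know whether they are variables or constraints, and they may know the whole instance up to isomorphism. An algorithm has ratio α if its output is always feasible and its expected value is within a factor α of the optimum. We may assume all outputs lie in [0,1].

Fix an instance and a k-round algorithm. Permute the identifiers and ports uniformly at random, and let ȳ(v) be the expected output of variable v.

**Lemma 4.** The vector ȳ is feasible, and it has ratio α if the algorithm does. If variables u and v have isomorphic rooted balls of radius k+1, then ȳ(u) = ȳ(v).

*Proof.* The constraints and the objective are linear. A node's output depends only on the ball of radius k+1 and the labels the node sees within it. These have the same distribution for u and v. ∎

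The bounds also apply, up to a constant factor in α, to algorithms that succeed only with constant probability. First repair violated constraints in O(1) extra rounds, leaving feasible outputs unchanged. For packing, then apply Markov's inequality. For covering, run on n² disjoint copies, each with its own block of identifiers. The cost is a sum of independent terms in [0,n] with total mean at least n². By Chebyshev's inequality, it is below half its mean with probability at most 4/n.

The next lemma lets us prove Theorems 1 and 2 for covering and packing only.

**Lemma 5.** Suppose no (k+1)-round algorithm has ratio 2α on a covering instance with n nodes and maximum degree Δ ≥ 2. Then there is a graph with at most (Δ²+1)n nodes and degree at most Δ² on which no k-round dominating set algorithm has ratio α.

*Proof.* Discard empty sets, and let τ be the integral optimum. Then |𝒮| ≤ Δ|U| ≤ Δ²τ.

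Take Δ² disjoint copies of the network. For each set S, add a hub adjacent to all copies of S. The hubs, together with an optimal cover in every copy, form a dominating set of size at most 2Δ²τ.

The original network can simulate this graph without slowdown. Given a fractional dominating set, move each element's weight to one of its sets, which takes one round. Then average over the copies and ignore the hubs. The result is a fractional cover. If the dominating set algorithm has ratio α, this cover has expected cost at most 2ατ. ∎

## 3. Proof of Theorem 1

We place a group of labels over each vertex of a high-girth graph. Choosing the label 0 everywhere gives a good solution, but local symmetries hide which label is 0. A counting argument shows that nonzero labels are much less useful.

The counting is inspired by Margulis's expander argument [Mar], which uses the absence of an invariant probability measure for SL₂ acting on nonzero vectors. A high-girth skeleton with large fibers also appears in [KS], with a different construction and analysis.

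### The labels

Let ρ = k+1, and let q be a prime with 4α < q = O(α). Take a q-regular bipartite graph X = (V,E) with girth greater than 2ρ+1 and q^{O(ρ)} vertices. The bipartite double cover of an Erdős–Sachs graph [ES] will do. By König's theorem, X has a proper edge coloring i : E → {0,…,q−1}. Each vertex meets every color exactly once.

Let R = ℤ/q^{ρ+1}ℤ and A = R². Write ν for the q-adic valuation on R, with ν(0) = ∞. For each color i, define

$$\Gamma_i=\big\{\big((r,\ ir+qr'),\ (r',\ ir'+qr)\big): r,r'\in R\big\},$$

$$C_i=\{(a_1,a_2)\in A:\ \nu(a_2-ia_1)>\nu(a_1)\}.$$

The set Γ_i is a subgroup of A×A and is invariant under swapping its two components.

**Lemma 6.**

1. The sets C_i are pairwise disjoint and do not contain 0.
2. If (a,a′) ∈ Γ_i is nonzero, then a ∈ C_i or a′ ∈ C_i.
3. For each x ∈ V and each of the q² elements g ∈ q^ρA, there is a map σ from the radius-ρ ball around x to A such that σ(x) = g and (σ(u),σ(v)) ∈ Γ_{i(uv)} on every edge uv of the ball.

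*Proof.* (1) Membership in C_i forces a₁ ≠ 0. If a lies in both C_i and C_j, then ν((i−j)a₁) > ν(a₁). For i ≠ j this is impossible, because i−j is a unit.

(2) By symmetry, assume ν(r) ≤ ν(r′). Then r ≠ 0 and ν(qr′) > ν(r), so a ∈ C_i.

(3) Let a ∈ q^jA with j ≥ 1. Put r = a₁ and choose r′ ∈ q^{j−1}R with qr′ = a₂−ia₁. This gives a′ ∈ q^{j−1}A with (a,a′) ∈ Γ_i. The ball is a tree, so we can extend σ outward from x in this way for ρ steps. ∎

### Covering

The variables are the pairs (x,a) ∈ V×A. For each edge e = xx′ of color i and each (g,g′) ∈ Γ_i, impose the constraint

$$\sum_{a\in C_i\cup\{0\}}\big(y(x,g+a)+y(x',g'+a)\big)\ \ge\ 1. \tag{1}$$

This is a set cover instance with q^{O(ρ)} = α^{O(k)} nodes.

*The optimum is at most |V|.* Set y(x,0) = 1 for all x. Since (−g,−g′) ∈ Γ_i, Lemma 6(2) shows that −g or −g′ lies in C_i ∪ {0}. So (1) holds.

*Symmetry.* Take x, g and σ as in Lemma 6(3). Translate the variables over each vertex u of the ball by σ(u). Translate the constraints over each edge uv of the ball by (σ(u),σ(v)). This is an automorphism of the part of the network lying over the ball.

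That part contains the radius-2ρ neighborhood of every variable over x. By Lemma 4, ȳ(x,0) = ȳ(x,g) for q² values of g. Writing Y for the total cost of ȳ, we obtain

$$\sum_x \bar y(x,0)\le Y/q^2.$$

*Counting.* Sum (1) with g = g′ = 0 over all edges. By Lemma 6(1), each variable with a nonzero label occurs at most once. Each variable (x,0) occurs q times. Hence

$$q|V|/2=|E|\le Y+q\cdot Y/q^2\le 2Y.$$

The ratio is at least q/4 > α.

### Packing

The variables are the triples (e,a,a′) with e = xx′ ∈ E and (a,a′) ∈ Γ_{i(e)}. Call a the variable's label at x, and a′ its label at x′.

For each (x,g) ∈ V×A there is a constraint of capacity 1. It contains the variables on edges e ∋ x whose label at x lies in g + C_{i(e)}. Again there are α^{O(k)} nodes.

*The optimum is at least |E|.* Select all variables (e,0,0). Constraint (x,g) contains such a variable only when −g ∈ C_{i(e)}. By Lemma 6(1), this holds for at most one edge at x.

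*Counting.* By Lemma 6(2), every variable with (a,a′) ≠ (0,0) belongs to some constraint (x,0). These variables therefore have total value at most |V|.

*Symmetry.* For e = xx′, take σ from Lemma 6(3) with σ(x) ≠ 0. Translation by σ sends (e,0,0) to a nonzero variable on the same edge. It maps the ball of radius 2ρ−1 ≥ k+1 around the first variable isomorphically onto that around the second. By Lemma 4, the zero variables also have total value at most |V|.

Thus ȳ has value at most 2|V|, and the ratio is at least q/4 > α. ∎

## 4. Proof of Theorem 2

We build classes of elements U₀,…,U_T that can be recognized only one at a time, starting from U_T. Hiding one more class costs either a factor q in element degree or a factor q in set size. After each increase in set size, the growth of element degrees starts afresh. This allows T = a² with degrees q^{O(a)}. The construction nests the degree-padding idea of [KMW16].

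### Comparing views

In a bipartite graph, write u ∼₀ v if u and v lie on the same side. Write u ∼_{r+1} v if they lie on the same side and have equally many neighbors in every ∼_r class. By induction, ∼_{r+1} refines ∼_r.

**Lemma 7.** If the girth exceeds 2r+1 and u ∼_r v, then the rooted radius-r balls around u and v are isomorphic.

*Proof.* Both balls are trees. Build the isomorphism outward, keeping each node at depth h equivalent to its image under ∼_{r−h}. For h < r, the node and its image have equally many neighbors in every ∼_{r−h−1} class. Their parents, if any, lie in the same such class. So their children can be matched class by class. ∎

### The instances

Put a = ⌈√k⌉+1, T = a² and q = ⌊α(T+1)⌋+1. Then a ≥ 2, q > T and 2(T−a) ≥ k+1. Define

$$c(t)=\lceil t/a\rceil,\qquad w_j=q^{\lfloor j/a\rfloor},\qquad d_t=q^{\,a+t-(c(t)-1)a}.$$

Note that q^{c(j+1)} = qw_j. Also, d_{j+1} = qd_j whenever a does not divide j. A set of size q^c is said to have *color* c.

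Start with N = q^{a+1}. For 0 ≤ j ≤ T, let U_j have Nw_j elements.

**Mixed sets.** For each 2 ≤ t ≤ T, create a family 𝒮_t of Nd_t sets of color c(t). Each of these sets has

- w_j elements of U_j for every j ≤ t−2, and
- h_t = q^{c(t)} − ∑_{j≤t−2} w_j elements of U_t.

It has no elements of U_{t−1}. We have h_t > 0 because the sum has fewer than q terms, each at most q^{c(t)−1}.

Distribute the incidences evenly within each class, allowing repeated incidences for now. Each element of U_j with j ≤ t−2 then lies in d_t sets of 𝒮_t. Each element of U_t lies in

$$g_t=d_th_t/w_t$$

of them. This is an integer, since w_t divides q^a. Put g₀ = g₁ = 0.

**Pure sets.** For 1 ≤ c ≤ a, let F_c be the sum of d_t over those t ∈ [2,T] with c(t) = c. An element of U₀ lies in exactly F_c mixed sets of color c. An element of U_j falls short of F_c by

$$p_{j,c}=\sum_{\substack{2\le t\le\min(j+1,T)\\ c(t)=c}}d_t\ -\ g_j\,\mathbf 1[c(j)=c].$$

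We claim that every p_{j,c} is nonnegative, and that p_{j,c(j+1)} ≥ 1 for 1 ≤ j < T. For j ≤ 1 this is immediate. For j ≥ 2 there are two cases.

- If a does not divide j, then c(j+1) = c(j) and g_j ≤ qd_j = d_{j+1}. Hence p_{j,c(j)} ≥ d_j.
- If a divides j, then w_j = q^{c(j)} and g_j ≤ d_j. Hence p_{j,c(j)} ≥ 0. If also j < T, then p_{j,c(j+1)} = d_{j+1}.

For every j and c, add p_{j,c} partitions of U_j into sets of size q^c. Finally, add one partition of U_T into sets of size q^{a+1}. This is the **packing instance**.

For the **covering instance**, also add one partition of every U_j, including U₀, into sets of size q, and increase F₁ by one.

**Lifting.** Replace each incidence multigraph by a finite lift (covering graph) of girth greater than 2k+3. Such lifts exist because free groups are residually finite; see also [KMW16, §3.2]. An M-fold lift multiplies N by M and preserves all neighbor counts and partitions. It also removes repeated incidences. We keep the name N.

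The maximum degree is at most q^{2a+2} = (αk)^{O(√k)}. Both instances have the following properties.

- **(P1)** Every element lies in exactly F_c sets of color c, for 1 ≤ c ≤ a. Only U_T meets sets of color a+1.
- **(P2)** Every U_j with j ≥ 1 is partitioned by N/q sets, each of size qw_j. In the covering instance this also holds for U₀.
- **(P3)** Any two nodes in the same U_j, or in the same 𝒮_t, are equivalent under every ∼_r.

For (P3), group the pure sets by class and color. These groups, the U_j and the 𝒮_t partition the nodes. A node's number of neighbors in each part depends only on its own part, so (P3) follows by induction on r.

Write U_{≤t} = U₀ ∪ … ∪ U_t.

**Lemma 8.** Let 1 ≤ t ≤ T and r = 2(T−t). All elements of U_{≤t} are equivalent under ∼_r. All sets of a given color contained in U_{≤t} are equivalent under ∼_{r+1}.

*Proof.* The second statement follows from the first. We prove the first by downward induction on t. It is trivial for t = T.

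Assume both statements for t, and take u ∈ U_{≤t−1}. The sets containing u that are not contained in U_{≤t} are exactly d_{t′} members of 𝒮_{t′} for each t′ > t. These counts do not depend on u.

By (P1), the number of remaining sets of each color containing u does not depend on u either. By (P3) and the induction hypothesis, all such u have the same number of neighbors in every ∼_{r+1} class. Hence they are equivalent under ∼_{r+2}. ∎

### Covering

By (P2), there is an integral cover of size (T+1)N/q.

Let ℱ be the family of color-1 sets contained in U_{≤a}. Every color-1 set meeting U_{≤a} belongs to ℱ. Since |U_a| = Nq, (P1) gives

$$|\mathcal F|=F_1|U_{\le a}|/q\ \ge\ NF_1.$$

By Lemmas 4, 7 and 8, ȳ takes a single value y_* on ℱ. By (P3), it takes a single value y_t on each 𝒮_t. The constraint of an element of U₀ therefore reads

$$F_1y_*+\sum_{t>a}d_ty_t\ \ge\ 1.$$

So the cost of ȳ is at least NF₁y_* + ∑_{t>a} Nd_t y_t ≥ N. The ratio is at least q/(T+1) > α.

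### Packing

Every set contains at most one element of U₀. Thus U₀ is an integral packing of value N.

By (P2), each U_j with j ≥ 1 has total value at most N/q under ȳ. We have |U₀| = |U₁|, and Lemmas 4, 7 and 8 show that ȳ is constant on U₀ ∪ U₁. So U₀ also has total value at most N/q.

Hence ȳ has value at most (T+1)N/q, and the ratio again exceeds α. ∎

## 5. Proof of Theorem 3

A b-matching is a set of edges with at most b_v edges at each vertex v. We may assume b_v ≤ n. Write b(Z) = ∑_{v∈Z} b_v.

We adapt a sparsifier of Solomon [Sol] and the bidding process of [BEKS], which builds on [BCS]. We then sample as in [GU]. To avoid paying for graph exponentiation in every phase, we pipeline it across phases. Pipelining was used for degree reduction in [GGJ].

### Reducing the degrees

Put D = 5λ. Each vertex v marks min(deg v, Db_v) incident edges. Let G′ consist of the edges marked by both endpoints.

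**Lemma 9.** OPT(G) ≤ 5·OPT(G′).

*Proof.* Let M be a maximal b-matching of G′, and let Z be its set of saturated vertices. Then b(Z) ≤ 2|M|. Let H be the set of vertices v ∉ Z with deg_G v > Db_v.

By maximality, an edge marked by v ∈ H either lies in M or has its other endpoint in Z ∪ H. There are at most λ|Z ∪ H| edges inside Z ∪ H, and each is marked at most twice. Therefore

$$(5\lambda-1)\,b(H)\le 2\lambda\,\big(b(Z)+b(H)\big),$$

which gives b(H) ≤ b(Z). Every edge of G lies in M or meets Z ∪ H. Hence OPT(G) ≤ |M| + b(Z) + b(H) ≤ 5|M|. ∎

From now on we work in G′, where deg v ≤ Db_v.

### A sampled bidding process

Logarithms are base 2. For a large constant C, put

$$\delta=\lceil(\log D)^{1/4}\rceil,\qquad T=\lceil\log_\delta D\rceil+2\delta,\qquad \eta=\frac1{2T},\qquad K=CT^2\log n.$$

Then T = O(log λ / log log λ).

Initially every vertex is alive and has counter c_v = 0, and every edge has x_e = 0. An edge is *live* if both endpoints are alive and x_e < 1.

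In advance, for each t = 0,…,T−1, every vertex v samples its incident edges independently with probability

$$p_{v,t}=\min\{1,\ K\delta^t/(Db_v)\}.$$

Iteration t has three steps.

1. Each live edge e = uv bids z_e = min{1−x_e, δ^{t−c_u−c_v}/D}. Other edges bid 0.
2. Each vertex v estimates its load ℓ_v = ∑_{e∋v} z_e/b_v. The estimate ℓ′_v is the sum of z_e/(b_v p_{v,t}) over its t-th sample.
3. Each x_e increases by z_e. If ℓ′_v ≥ 1/δ, then c_v increases by one. A vertex dies once the sum of its estimates reaches 1.

In particular, an alive vertex has c_v ≤ δ−1.

**Lemma 10.** With high probability, the following hold.

1. In every iteration, ℓ_v ≤ 2 and |ℓ′_v−ℓ_v| ≤ η for every v.
2. For all s ≤ t, the t-th sample of any vertex contains at most 4Kδ^{t−s+2δ} edges that are live at the start of iteration s.
3. At the end, ∑_{e∋v} x_e ≤ 4b_v for every v, and OPT(G′) ≤ 5∑_e x_e.

*Proof.* (1) We use induction on t. In iteration 0, ℓ_v ≤ 1.

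Condition on the earlier iterations and suppose ℓ_v ≤ 2. If p_{v,t} = 1, the estimate is exact. Otherwise it is a sum of independent terms in [0,1/K] with mean ℓ_v. By Bernstein's inequality, its error exceeds η with probability at most 2exp(−Kη²/5) = n^{−Ω(C)}.

If c_v increases, no bid at v grows in the next iteration. If c_v does not increase, then ℓ_v ≤ 1/δ+η ≤ 2/δ, and each bid grows by a factor of at most δ. In both cases the next load is at most 2.

(2) An edge live at the start of iteration s ≥ 1 was not filled in iteration s−1. Its bid in that iteration was therefore at least δ^{s−2δ}/D. By (1), vertex v has at most 2Db_vδ^{2δ−s} such edges. This bound also holds for s = 0.

The t-th sample is independent of the iterations before s. It contains at most 2Kδ^{t−s+2δ} of these edges in expectation. A Chernoff bound and a union bound finish the proof.

(3) Before the last iteration in which v is alive, its estimates sum to less than 1. Its total load is thus at most 1+Tη+2 ≤ 4.

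A dead vertex has total load at least 1−Tη = 1/2. So the dead vertices have total capacity at most 4∑_e x_e.

In iteration T−1, every live edge bids 1−x_e. At the end, therefore, every edge has x_e = 1 or a dead endpoint. A b-matching has at most ∑_e x_e edges of the first kind and at most 4∑_e x_e of the second. ∎

### Pipelined simulation

We use the standard O(1)-round MPC primitives for sorting, aggregation and broadcasting [GSZ].

Let κ > 0 be a small constant depending on γ. Let B = 2^h be the largest power of two not exceeding max{1, κ√T}. Split the iterations into ⌈T/B⌉ blocks, where block j starts at iteration jB.

A vertex's *history* consists of its capacity and its counters, estimates and status in all iterations so far. It has polylogarithmic size. The histories of an edge's endpoints determine its value, its next bid and whether it is live.

For s ≤ jB, define a directed graph H_j(s). It has an arc v→u if v sampled uv for some iteration of block j and uv is live at the start of iteration s. Each arc records the iterations for which it was sampled. An iteration at v needs only the histories of v and its sampled live neighbors. So v can simulate block j from its radius-B out-ball in H_j(jB) and the current histories of the vertices in that ball.

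We run stages i = −h,…,⌈T/B⌉−1 and put s_i = max(i,0)·B. We maintain this invariant:

> At the start of stage i, all iterations before s_i are complete. For each block j with 0 ≤ j−i ≤ h, every vertex stores its out-ball of radius B/2^{j−i} in H_j(s_i), with current histories.

Initially this requires only radius-1 balls for block 0. Stage i has four steps.

1. For each stored block j > i, double the radius of every ball by fetching the balls of its members.
2. If i ≥ 0, simulate block i.
3. Distribute the new histories and delete arcs that are no longer live.
4. Create radius-1 balls for block i+h+1, if it exists.

Since H_j(s_{i+1}) is a subgraph of H_j(s_i), these steps restore the invariant.

It remains to bound the sizes of the balls. Put r = j−i. By Lemma 10(2), the out-degree of H_j(s_i) is at most

$$4KB\,\delta^{(r+1)B+2\delta}.$$

Even after doubling, the radius is at most 2B/2^r. Since (r+1)/2^r ≤ 1, the logarithm of the ball's size is

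$$O\big(B^2\log\delta+B\delta\log\delta+B\log\log n\big)=O(\kappa^2\log n)+o(\log n).$$

Here we used T log δ = O(log n) and δ = O(log^{1/4} n).

For small κ and large n, every ball has size at most n^{γ/4}. Each vertex then handles Õ(n^{γ/2}) words of ball data per stage, including the duplicates fetched during doubling. The samples take Õ(m) words in total. So each stage takes O(1) rounds within the stated memory. The number of stages is h + ⌈T/B⌉ = O(√T).

### Rounding

Select each edge independently with probability x_e/16. Keep a selected edge if each endpoint v has fewer than b_v other selected edges. The kept edges form a b-matching.

By Lemma 10(3) and Markov's inequality, each endpoint rejects a selected edge with probability at most 1/4. By Lemmas 9 and 10, the expected size is at least

$$\frac1{32}\sum_e x_e\ \ge\ \frac{\mathrm{OPT}(G)}{800}.$$

The size never exceeds OPT(G), so it is at least OPT(G)/1600 with constant probability. Run O(log n) roundings in parallel and return the largest. ∎

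## 6. What remains open

Theorem 3 improves the Ghaffari–Uitto bound for approximate matching by a factor of (log log n)^{3/2}, but it does not lower the exponent 1/2. Unlike [LMRS], it takes an arboricity bound as input, and it uses more total memory when λ is small.

Theorems 1 and 2 use different instances, so they do not give a joint bound in n and Δ. They also do not apply to matching or vertex cover in graphs, whose LOCAL complexity as a function of n remains open.
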